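\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\Qbar{\overline{\Q}}
\def\Gal{\mathrm{Gal}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Sym{\mathrm{Sym}}
\def\ad{\mathrm{ad}}
\def\Spec{\mathrm{Spec}}
\def\unr{\mathrm{unr}}
\def\wt{\mathrm{wt}}
\def\g{\mathfrak g}
\def\bb{\mathfrak b}
\def\ttt{\mathfrak t}
\def\h{\mathfrak h}
\def\s{\mathfrak s}
\def\rr{\mathfrak r}
\def\Ot{\mathcal O}
\def\D{\mathcal D}
\def\Rob{\mathcal R}
\def\GG{\mathcal G}
\def\BB{\mathcal B}
\def\PP{\mathcal P}
\def\BdR{B_{\mathrm{dR}}^{+}}
\def\Drig{D_{\mathrm{rig}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\title{Exceptional Monodromy at Level One}
\author{Claude}
\date{Autonomous unpublished manuscript}

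\begin{document}
\maketitle

\begin{abstract}
For every prime $p$, we show that each of the adjoint groups $G_2$, $F_4$, $E_7$ and $E_8$ is the algebraic monodromy group of infinitely many $p$-adic representations of $\Gal(\Qbar/\Q)$ which are crystalline at $p$ and unramified at all other primes. The same is true of any adjoint group whose Weyl group contains $-1$ and, over an arbitrary imaginary quadratic field, of any adjoint group at all. This settles the Galois-theoretic form of a question of Serre with no auxiliary ramification and no condition on $p$.
\end{abstract}

\section{Introduction}

In~\cite{SerreMot}, Serre asked whether exceptional groups occur as motivic Galois groups. Motives of type $G_2$ were constructed by Dettweiler and Reiter~\cite{DR}, of types $E_7$ and $E_8$ by Yun~\cite{Yun}, and of type $E_6$ (over CM fields) by Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis~\cite{E6}. By the Fontaine--Mazur conjecture, Serre's question should amount to asking for geometric $p$-adic Galois representations with Zariski dense image in a given group $G$. In this form it was studied by Patrikis, who treated all the exceptional types, first for a set of primes $p$ of density one~\cite{Pat1} and then for all $p$ beyond an explicit bound~\cite{Pat2}. Fakhruddin, Khare and Patrikis~\cite{FKP} treat general $G$ when $p$ is large.

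In this paper we ask for the least possible ramification. Say that a $p$-adic Galois representation has \emph{level one} if it is crystalline at the places above $p$ and unramified at all other finite places. These are the representations that should come from motives with good reduction everywhere. For classical groups they may be obtained from automorphic forms; see Chenevier and Renard~\cite{CR}, who also study $G_2$. For $F_4$ their existence is predicted by computations of Shan~\cite{Shan}, which assume conjectures of Arthur and Langlands. To our knowledge, no level one representation of $\Gal(\Qbar/\Q)$ with monodromy $F_4$, $E_7$ or $E_8$ has been constructed before, for any $p$. We construct infinitely many for every $p$, and we prescribe their Hodge--Tate weights within a congruence class.

\medskip

The idea of starting from a two dimensional representation and composing it with the principal homomorphism $\PGL_2 \rightarrow G$ is due to Patrikis~\cite{Pat1}. He does this modulo $p$, and then lifts by the method of Ramakrishna. That method annihilates a dual Selmer group by allowing ramification at auxiliary primes, so it gives no control of the level. We make the composite $\rho_0$ in characteristic zero, starting from a cusp form of level one, and we never study its reduction. Three facts then work together:
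\begin{itemize}
\item[(i)] the adjoint Selmer group of $\rho_0$ is zero,
\item[(ii)] $\rho_0$ is odd, and has a non-critical triangulation at $p$,
\item[(iii)] a proper subalgebra of $\mathrm{Lie}(G)$ containing the principal $\mathfrak{sl}_2$ cannot separate the simple roots.
\end{itemize}
The first is a consequence of two theorems of Newton and Thorne~\cite{NTad,NTsym}, and is the deep input. The first two imply that $\rho_0$ moves in a trianguline family in which the weights vary freely. For $\GL_n$ and unitary groups this principle is due to Kisin~\cite{Kisin}, Bella\"{\i}che--Chenevier~\cite{BC} and Chenevier~\cite{Chen}. The third shows that the monodromy group becomes all of $G$ as soon as the weights are moved in a general direction.

\medskip

We do not prove that our representations are motivic or automorphic, or that they belong to compatible systems. When $-1$ is not in the Weyl group, the monodromy group over $\Q$ has two components, as it does for $E_6$ in~\cite{Pat1}; we say nothing about connected monodromy over $\Q$ in that case.

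\section{Results}

Write $\Gal_L$ for the absolute Galois group of a field $L$. Let $p$ be any prime and let $v$ be the valuation on $\Qbar_p$ with $v(p)=1$. The cyclotomic character $\chi$ has Hodge--Tate weight $+1$. Let $\tau$ denote Ramanujan's function.

Let $G$ be a split semisimple group of adjoint type, with a pinning $(B,T,\{e_i\})$ and simple roots $\alpha_1,\dots,\alpha_r$. The Lie algebras of $G$, $B$, $T$ are $\g$, $\bb$, $\ttt$, and we regard cocharacters of $T$ as elements of $\ttt$. A representation valued in $G$ is crystalline if its action on $\g$ is. Let $\theta$ be the pinned automorphism of $G$ which acts on $T$ as $-w_0$, where $w_0$ is the longest element of the Weyl group. Thus $\theta=1$ exactly when $G$ has no factor of type $A_n$ ($n \ge 2$), $D_{2n+1}$ or $E_6$.

\begin{theorem} \label{theorem:main}
Suppose that $\theta = 1$. There exist a finite extension $E/\Q_p$ and positive integers $w$ and $M$ with the following property. Let $m_1,\dots,m_r$ be any distinct integers which are greater than $w$ and congruent to $w$ modulo $M$. Then there is a continuous representation $\rho: \Gal_{\Q} \rightarrow G(E)$ such that:
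\begin{enumerate}
\item $\rho$ is unramified at every prime different from $p$.
\item $\rho$ is crystalline at $p$, and its Hodge--Tate cocharacter is the cocharacter $\kappa$ with $\langle \alpha_i,\kappa \rangle = m_i$ for all $i$.
\item The image of $\rho$ is Zariski dense in $G$.
\end{enumerate}
If $\tau(p) \ne 0$, one may take $w=11$ and $E=\Q_p$, and the image is then open in $G(\Q_p)$.
\end{theorem}

For the remaining groups we need a quadratic field.

\begin{theorem} \label{theorem:outer}
Suppose that $\theta \ne 1$, and let $K$ be any imaginary quadratic field. There exist $E$, $w$ and $M$ such that, for all $m_1,\dots,m_r$ as above, there is a continuous representation $\rho: \Gal_{\Q} \rightarrow G(E) \rtimes \langle \theta \rangle$ with the following properties. The inverse image of $G(E)$ is $\Gal_K$. The restriction $\rho|_{\Gal_K}$ has level one, has Hodge--Tate cocharacters $\kappa$ and $\theta\kappa$ at the two $p$-adic embeddings of $K$, and has Zariski dense image in $G$.
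\end{theorem}

In particular, over any imaginary quadratic field and for any $p$, every adjoint group is the monodromy group of infinitely many representations of level one. One may also pass to groups which are not adjoint.

\begin{cor} \label{cor:lift}
Let $H$ be a connected reductive group over $\Qbar_p$ with connected centre, whose adjoint group has $\theta=1$. There are infinitely many representations $\Gal_{\Q} \rightarrow H(\Qbar_p)$ of level one, distinct up to conjugation and twist, whose algebraic monodromy group contains the derived group of $H$.
\end{cor}

For example, there are irreducible $56$-dimensional representations of level one whose monodromy group has derived group $E_7$.

\medskip

To treat both theorems at once, put $K=\Q$ if $\theta=1$. Let $\GG = G \rtimes \langle\theta\rangle \subset \GL(\g)$ and $\BB = B \rtimes \langle\theta\rangle$. We identify $\GG/G$ with $\Gal(K/\Q)$, and \emph{all Galois representations valued in $\GG$ are required to induce the natural map to $\Gal(K/\Q)$}. Let $\psi: \Gal_{\Q} \rightarrow \{\pm 1\}$ be the character with kernel $\Gal_K$. Let $S$ consist of $p$, $\infty$ and the primes ramified in $K$, and let $\Gal_{\Q,S}$ be the Galois group of the maximal extension unramified outside $S$. Let $F$ be the completion of $K$ at a place above $p$. The coefficient field $E$ always contains $F$.

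\section{Generalities on the principal homomorphism}

Let $\nu$ be the cocharacter with $\langle \alpha_i,\nu\rangle = 1$ for all $i$, and let $e = \sum e_i$. There is an $\mathfrak{sl}_2$-triple $(e,2\nu,e^-)$, where $e^- = \sum e_i^-$ and $e_i^-$ is a non-zero root vector for $-\alpha_i$. It spans a subalgebra $\s$, and defines the principal homomorphism $\iota: \PGL_2 \rightarrow G$. The image of $\iota$ commutes with $\theta$. Put $V_{n} = \Sym^{2n} \otimes \det^{-n}$. By a theorem of Kostant~\cite{Kostant1},
$$\g = V_{n_1} \oplus \cdots \oplus V_{n_r}$$
as a representation of $\PGL_2$, where the $n_j \ge 1$ are the exponents of $G$. In particular $\g^{\s} = 0$. The first three lemmas below are standard Lie theory, but we include their proofs.

\begin{lemma} \label{lemma:sign}
The involution $\theta$ acts on the $V_n$-isotypic part of $\g$ by $(-1)^{n+1}$.
\end{lemma}

\begin{proof}
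Since $\theta=-w_0$ on $\ttt$, it acts on $\ttt/W$ as the scalar $-1$ does, where $W$ is the Weyl group. Kostant's isomorphism $e^- + \g^e \simeq \ttt/W$ (see~\cite{Kostant2}) commutes with $\theta$. It carries the action of scalars on $\ttt/W$ to the action on $\g^e$ for which the highest weight vectors of $V_n$ have weight $n+1$.
\end{proof}

In the next two lemmas we work over an algebraically closed field of characteristic zero.

\begin{lemma} \label{lemma:ss}
Any subalgebra of $\g$ normalized by $\s$ is semisimple or zero.
\end{lemma}

\begin{proof}
Let $\rr$ be its radical. Then $\rr$ is normalized by $\s$, and $\rr = [\s,\rr]$ because $\g^{\s}=0$. As $\rr$ is also the radical of $\s + \rr$, it follows that $\rr$ acts nilpotently on $\g$. If $\rr \ne 0$, then $\iota(\PGL_2)$ normalizes a non-trivial unipotent group. It therefore lies in a proper parabolic subgroup~\cite{BT}, and hence in a proper Levi subgroup. The centre of this Levi subgroup contradicts $\g^{\s}=0$.
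\end{proof}

\begin{df}
A cocharacter $\kappa$ of $T$ is \emph{separating} if the integers $\langle\alpha_i,\kappa\rangle$ are positive and pairwise distinct.
\end{df}

\begin{lemma} \label{lemma:sep}
Let $\h \subset \g$ be a subalgebra which is normalized by $\s$ and contains a conjugate of a separating cocharacter $\kappa$. Then $\h=\g$.
\end{lemma}

\begin{proof}
Since $\kappa$ is regular, the centralizer of $\h$ is abelian. It is normalized by $\s$, so it is zero by Lemma~\ref{lemma:ss}. The same lemma shows that $\h$ is semisimple, so its derivations are inner. Thus $\h$ is its own normalizer, and $\s \subset \h$.

The centralizer $\ttt' = \ttt \cap \h$ of $\nu$ in $\h$ is a Cartan subalgebra of $\h$, and $\nu$ determines a system of positive roots for it. The components of $e$ under the action of $\ttt'$ lie in $\h$, so each $\alpha_i$ restricts to a positive root of $\h$. Conjugating within $\h$, we find a conjugate of $\kappa$ which lies in $\ttt'$ and is dominant for $\h$. It is then dominant for $\g$, so it equals $\kappa$. Hence $\kappa \in \h$. The eigenvalues of $\ad(\kappa)$ on $e_1,\dots,e_r$ are distinct and $e \in \h$, so every $e_i$ lies in $\h$. Likewise every $e_i^-$ lies in $\h$, and these vectors generate $\g$.
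\end{proof}

\begin{lemma} \label{lemma:dense}
Let $\rho_n: \Gal_K \rightarrow G(E)$ be representations converging pointwise to a representation whose image is Zariski dense in $\iota(\PGL_2)$. Suppose that the Zariski closure of the image of each $\rho_n$ contains, over some extension of $E$, a conjugate of a separating cocharacter. Then $\rho_n$ has Zariski dense image for all large $n$.
\end{lemma}

\begin{proof}
Let $\h_n$ be the Lie algebra of the Zariski closure, and suppose that $\h_n \ne \g$ infinitely often. The $E$-points of a Grassmannian are compact, so after passing to a subsequence the $\h_n$ converge to a proper subalgebra $\h$. It is stable under the limiting representation, hence normalized by $\s$, hence semisimple. Therefore $H^1(\h,\g/\h)=0$. By Richardson's rigidity theorem~\cite{Rich}, the conjugacy class of $\h$ is then open in the variety of subalgebras of its dimension. So $\h_n$ is conjugate to $\h$ over $\overline{E}$ for large $n$. This contradicts Lemma~\ref{lemma:sep}.
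\end{proof}

\subsection{The Strategy}

Let $\rho_0$ be the composite of $\iota$ with the representation attached to a level one eigenform of weight $w+1$, twisted by $\theta$ outside $\Gal_K$. Its Hodge--Tate cocharacter $w\nu$ takes the same value on all simple roots. By Lemma~\ref{lemma:dense}, it is enough to approximate $\rho_0$ by level one representations with separating Hodge--Tate cocharacters.

We deform $\rho_0$ together with a triangulation at $p$. Because $\rho_0$ is odd, there are at least $\dim \bb$ independent first order deformations. Preserving the triangulation imposes $\dim \g/\bb$ conditions, and fixing the weights imposes $r$ more. These add up to exactly $\dim \bb$ conditions. A deformation satisfying all of them is de Rham, and so is trivial by the theorems of Newton and Thorne. The conditions are therefore independent, there are no obstructions, and the weights can be moved at will. The local facts needed for this argument are proved in Section~\ref{section:local}.

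\section{Deformations of level one}

\subsection{The Initial Representation}

\begin{lemma} \label{lemma:form}
There is a normalized cuspidal eigenform $f = \sum a_n q^n$ for $\SL_2(\Z)$, with coefficients in $\Qbar_p$ and of some weight $w+1$, such that $v(a_p) < w/2$. If $\tau(p) \ne 0$ one may take $f = \Delta$.
\end{lemma}

\begin{proof}
We have $\tau(2)=-24$ and $\tau(3)=252$. For $p \ge 5$, Deligne's bound gives $|\tau(p)| \le 2p^{11/2} < p^6$. So $v(\tau(p)) \le 5$ whenever $\tau(p) \ne 0$, which is the case for $p \le 13$. If $p \ge 17$ then $X_0(p)$ has positive genus, so there is a newform of weight two and level $\Gamma_0(p)$. Its $U_p$-eigenvalue is $\pm 1$, and it is congruent to a cusp form of level one and weight $p+1$ (\cite{SerreZeta}, Th\'eor\`eme~11). Hence $T_p$ is not nilpotent modulo $p$ in weight $p+1$, and some eigenform of that weight has $v(a_p)=0$.
\end{proof}

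Fix such an $f$, let $E$ be generated over $F$ by its coefficients, and let $\rho_f: \Gal_{\Q} \rightarrow \GL_2(E)$ be the associated representation, with determinant $\chi^w$. It has level one, and its projective image is Zariski dense in $\PGL_2$ by~\cite{Ribet}. The roots $a$, $b$ of $X^2 - a_p X + p^w$ have different valuations, so they lie in $E$. We order them so that $v(a)<v(b)$, and put $u = a/b$. By Deligne's theorem $u$ has complex absolute value one. Consequently
\begin{equation} \label{eq:u}
u^h \ne \pm 1 \ \text{ for } h \ne 0, \qquad u^h \ne \pm p^{\pm 1} \ \text{ for all } h \in \Z.
\end{equation}
Define $\rho_0: \Gal_{\Q,S} \rightarrow \GG(E)$ by $\rho_0(\gamma) = \iota(\rho_f(\gamma))$ for $\gamma \in \Gal_K$, and $\rho_0(\gamma) = \iota(\rho_f(\gamma))\theta$ otherwise. From now on $\g$ has coefficients in $E$ and Galois acts on it through $\rho_0$. By Lemma~\ref{lemma:sign},
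\begin{equation} \label{eq:dec}
\g = \bigoplus_{j=1}^r V_{n_j}(\rho_f) \otimes \psi^{n_j+1}.
\end{equation}
(If $\theta=1$, that lemma says that all $n_j$ are odd.) Complex conjugation $c$ has trace $(-1)^n$ on $V_n(\rho_f)$, and so trace $-r$ on $\g$. Thus $\dim \g^{c=-1} = \dim \bb$. Since $\g$ has no invariants, the global Euler characteristic formula gives
\begin{equation} \label{eq:euler}
\dim H^1(\Gal_{\Q,S},\g) = \dim \bb + \dim H^2(\Gal_{\Q,S},\g).
\end{equation}

We use the following results.

\begin{theorem}[Newton--Thorne] \label{theorem:NT} \
\begin{enumerate}
\item \emph{(\cite{NTsym})} All symmetric powers of a cuspidal eigenform of level one are automorphic and cuspidal.
\item \emph{(\cite{NTad}, Theorem~A)} Let $L$ be a CM field with totally real subfield $L^+$, and let $\varrho$ be the $p$-adic representation attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_N$ over $L$. Extend $\ad\,\varrho$ to $\Gal_{L^+}$ by means of the conjugate self-duality. If the image of $\Gal_{L(\mu_{p^\infty})}$ is enormous, then $H^1_f(L^+,\ad\,\varrho)=0$.
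\end{enumerate}
\end{theorem}

There is no hypothesis on $p$ or on the residual representation. By~\cite{NTad}, \S 2, a group is enormous if the identity component of its Zariski closure acts irreducibly and contains a regular semisimple element.

\begin{lemma} \label{lemma:selmer}
A class in $H^1(\Gal_{\Q,S},\g)$ whose restriction at $p$ lies in $H^1_g(\Q_p,\g)$ is zero.
\end{lemma}

\begin{proof}
Let $L=K$ if $\theta \ne 1$, and otherwise let $L$ be any imaginary quadratic field. Let $\psi_L$ be its quadratic character. The representation $V_m(\rho_f)$ is orthogonal. By Theorem~\ref{theorem:NT}(1) and quadratic base change~\cite{AC}, its restriction $\varrho$ to $\Gal_L$ comes from a regular algebraic, conjugate self-dual representation of $\GL_{2m+1}$, which is cuspidal because $2m+1$ is odd. The projective image of $\Gal_{L(\mu_{p^\infty})}$ under $\rho_f$ is still dense in $\PGL_2$, so its image under $\varrho$ is enormous. An element $\gamma \notin \Gal_L$ acts on $\ad\,\varrho$ by conjugation followed by $X \mapsto -{}^tX$. Hence
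$$\ad\,\varrho = \wedge^2 V_m(\rho_f) \oplus \left(\Sym^2 V_m(\rho_f) \otimes \psi_L\right) = \bigoplus_{n=0}^{2m} V_n(\rho_f) \otimes \psi_L^{n+1}.$$
Taking $m$ large, Theorem~\ref{theorem:NT}(2) and~(\ref{eq:dec}) show that $H^1_f(\Q,\g)=0$.

It remains to compare local conditions. The representation $\g$ is self-dual. For $\ell \ne p$, the Frobenius eigenvalues on $\g$ have complex absolute value one, so $H^0(\Q_\ell,\g(1))=0$ and $H^1(\Q_\ell,\g) = H^1_f(\Q_\ell,\g)$. At $p$, the quotient $H^1_g/H^1_f$ is dual to $D_{\mathrm{cris}}(\g(1))^{\varphi=1}$ (\cite{BK}, Corollary~3.8.4). The eigenvalues of $\varphi$ on $D_{\mathrm{cris}}(\g)$ are of the form $\pm u^h$, so this space vanishes by~(\ref{eq:u}).
\end{proof}

\subsection{Trianguline Deformations}

A \emph{triangulation} of a representation $\Gal_{\Q_p} \rightarrow \GG(A)$ is a reduction to $\BB$ of its $(\varphi,\Gamma)$-module; see Definition~\ref{df:tri}. It has a \emph{weight} $\kappa \in \ttt \otimes A$, and \emph{parameters} $\delta_\lambda: F^\times \rightarrow A^\times$ indexed by the characters $\lambda$ of $T$. In Section~\ref{section:example} we equip $\rho_0$ with a triangulation $\beta_0$ of weight $w\nu$.

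Given an artinian local $E$-algebra $A$ with residue field $E$, define $\D(A)$ to be the set of pairs $(\rho,\beta)$ where:
\begin{enumerate}
\item $\rho: \Gal_{\Q,S} \rightarrow \GG(A)$ is a continuous lift of $\rho_0$.
\item $\beta$ is a triangulation of $\rho|_{\Gal_{\Q_p}}$ lifting $\beta_0$.
\end{enumerate}
We do not divide by conjugation. The next statement is proved in Section~\ref{section:families}.

\begin{theorem} \label{theorem:rep}
There exist an affinoid $Z$ over $E$, a point $z_0 \in Z(E)$, and a continuous representation $\rho_Z: \Gal_{\Q,S} \rightarrow \GG(\Ot(Z))$ with a triangulation at $p$, specializing at $z_0$ to $(\rho_0,\beta_0)$, such that $R = \widehat{\Ot}_{Z,z_0}$ with the induced pair pro-represents $\D$.
\end{theorem}

The weight of this triangulation is a morphism $\kappa$ from $Z$ to the affine space $\ttt$.

\begin{theorem} \label{theorem:smooth}
The ring $R$ is a power series ring over $E$, and the derivative of $\kappa$ at $z_0$ is surjective.
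\end{theorem}

\begin{proof}
Let $D_0(\g/\bb)$ be the quotient of $\Drig(\g)$ defined by $\beta_0$, and consider
$$\Phi: H^1(\Gal_{\Q,S},\g) \rightarrow H^1(\Q_p,\g) = H^1(\Drig(\g)) \rightarrow H^1(D_0(\g/\bb)).$$
The target has dimension $\dim \bb - r$, by Lemma~\ref{lemma:coh}. By Lemma~\ref{lemma:obs}, the tangent space $\D(E[\epsilon])$ is the space of cocycles whose class lies in $\ker \Phi$. The coboundaries have dimension $\dim \g$, so~(\ref{eq:euler}) gives
\begin{equation} \label{eq:count}
\dim \D(E[\epsilon]) = \dim \g + r + \dim H^2(\Gal_{\Q,S},\g) + \dim \mathrm{coker}\,\Phi.
\end{equation}

Let $\xi$ be a cocycle in the kernel of $d\kappa: \D(E[\epsilon]) \rightarrow \ttt$. The corresponding deformation has a triangulation of weight $w\nu$, so by Lemma~\ref{lemma:dR} its action on $\g \otimes E[\epsilon]$ is de Rham. Thus the image of $\xi$ in $H^1(\Q_p,\mathrm{End}(\g))$ lies in $H^1_g$. As $\g$ is a direct summand of $\mathrm{End}(\g)$, the class of $\xi$ lies in $H^1_g(\Q_p,\g)$. By Lemma~\ref{lemma:selmer}, $\xi$ is a coboundary. Therefore
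$$\dim \D(E[\epsilon]) \le \dim \g + \mathrm{rank}(d\kappa) \le \dim \g + r.$$
Comparing with~(\ref{eq:count}), we see that $d\kappa$ and $\Phi$ are surjective and that $H^2(\Gal_{\Q,S},\g)=0$.

Now let $A' \rightarrow A$ be a small extension and let $(\rho,\beta) \in \D(A)$. Since $H^2$ vanishes, $\rho$ lifts to $A'$. Since $\Phi$ is surjective, Lemma~\ref{lemma:obs} allows us to alter the lift by a cocycle so that $\beta$ lifts too. Hence $\D$ is formally smooth.
\end{proof}

\begin{lemma} \label{lemma:unram}
After shrinking $Z$ around $z_0$, the restriction $\rho_Z|_{\Gal_K}$ is unramified at all finite places not above $p$.
\end{lemma}

\begin{proof}
Let $\mathfrak q \nmid p$ be one of the finitely many primes of $K$ above $S$. Suppose that a lift of $\rho_0$ to $A'$ is unramified at $\mathfrak q$ modulo an ideal $I$ killed by the maximal ideal. Its restriction to inertia is then a Frobenius-equivariant homomorphism $\Z_p(1) \rightarrow \g \otimes I$. This is zero, since the Frobenius eigenvalues on $\g$ have absolute value one. By induction every artinian lift is unramified at $\mathfrak q$. So the ideal of $\Ot(Z)$ generated by the entries of $\rho_Z(\gamma)-1$, for $\gamma$ in the inertia group, vanishes in $R$. Being finitely generated, it vanishes near $z_0$.
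\end{proof}

\subsection{Crystalline Points}

\begin{proof}[Proof of Theorems~\ref{theorem:main} and~\ref{theorem:outer}]
By Theorem~\ref{theorem:smooth} and the implicit function theorem, the map $Z(E) \rightarrow \ttt(E)$ has a continuous section $\kappa \mapsto z(\kappa)$ near $w\nu$, with $z(w\nu)=z_0$. Let $\kappa$ be a cocharacter such that the integers $m_i = \langle\alpha_i,\kappa\rangle$ are distinct, greater than $w$, and congruent to $w$ modulo $M$. Note that $m_i > M$. We show that the specialization $\rho_\kappa$ of $\rho_Z$ at $z(\kappa)$ has the required properties, for all such $\kappa$, once $M$ is sufficiently divisible. Lemma~\ref{lemma:unram} deals with the primes other than $p$.

At $p$ we check the two hypotheses of Lemma~\ref{lemma:crys}. For an embedding $\sigma: F \rightarrow E$, put $\kappa_\sigma = \kappa$ if $\sigma$ is the inclusion and $\kappa_\sigma=\theta\kappa$ otherwise. Let $\alpha$ be a root, and let $\delta_\alpha$ be the corresponding parameter at $z(\kappa)$. The character
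$$y \mapsto \delta_\alpha(y) \prod_\sigma \sigma(y)^{-\langle \alpha,\kappa_\sigma\rangle}$$
of $\Ot_F^\times$ has all weights zero. It thus has finite order, and takes values in the finite group of roots of unity of $E$. The analogous character at $z_0$ is trivial. As $M$ becomes more divisible, its values on a finite set of topological generators tend to $1$, uniformly in $\kappa$. So it is eventually trivial, which is the first hypothesis. Next, $v(\delta_\alpha(p))$ is constant near $z_0$, whereas $|\sum_\sigma \langle\alpha,\kappa_\sigma\rangle| > M$. This gives the second hypothesis for large $M$.

Hence $\rho_\kappa|_{\Gal_F}$ is crystalline. On any representation of $G$ its $\sigma$-Hodge--Tate weights are the $\langle\lambda,\kappa_\sigma\rangle$, as $\lambda$ runs over the weights of that representation, so its Hodge--Tate cocharacters are the $\kappa_\sigma$. If $p$ splits in $K$, the other place above $p$ is handled by conjugating by an element of $\Gal_{\Q}$ outside $\Gal_K$, which replaces $\kappa$ by $\theta\kappa$.

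A Hodge--Tate cocharacter factors through the algebraic monodromy group, and $\kappa$ is separating. If density failed for some $\kappa$ for each $M=n!$, we would obtain a sequence contradicting Lemma~\ref{lemma:dense}. So $\rho_\kappa(\Gal_K)$ is Zariski dense in $G$ once $M$ is sufficiently divisible.

Finally, suppose that $\theta=1$ and $\tau(p)\ne 0$, and take $f=\Delta$. Then $E=\Q_p$ and $w=11$. The Lie algebra of the image has the same derived algebra as the Lie algebra of its Zariski closure. So it equals $\g$, and the image is open.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
Let $\rho$ be given by Theorem~\ref{theorem:main} for the adjoint group $G$ of $H$. The kernel of $H \rightarrow G$ is a central torus. By theorems of Tate, Wintenberger and Conrad (see~\cite{Pat3}), $\rho$ has a lift $\widetilde{\rho}$ to $H$ which is unramified almost everywhere, and $\rho|_{\Gal_{\Q_p}}$ has a crystalline lift. For $\ell \ne p$, the restriction of $\widetilde{\rho}$ to inertia is a central character which factors through $\Z_\ell^\times$. At $p$, the two lifts differ on inertia by a central character of $\Z_p^\times$. These characters together define a character of $\Gal_{\Q}^{\mathrm{ab}} = \prod_\ell \Z_\ell^\times$. Twisting $\widetilde{\rho}$ by its inverse gives a lift of level one. Distinct $\kappa$ give distinct representations valued in $G$.
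\end{proof}

\section{$(\varphi,\Gamma)$-Modules} \label{section:local}

This section contains the local arguments. For $\GL_n$ they are due to Kisin~\cite{Kisin}, Bella\"{\i}che and Chenevier (\cite{BC}, Chapter~2), and Kedlaya, Pottharst and Xiao~\cite{KPX}. We adapt them to $\GG$. Our reference for the foundations is~\cite{KPX}, where all primes $p$ are allowed.

\subsection{Definitions}

For an affinoid $E$-algebra $A$, let $\Rob_A$ be the Robba ring of $\Q_p$ with coefficients in $A$. Its elements are Laurent series over $A$. The functor $\Drig$, from representations of $\Gal_{\Q_p}$ on finite projective $A$-modules to $(\varphi,\Gamma)$-modules over $\Rob_A$, commutes with tensor products and base change, and preserves cohomology. We need three further facts. Write $x$ for the inclusion $\Q_p^\times \rightarrow E^\times$, and $\unr(t)$ for the unramified character sending $p$ to $t$.

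\begin{itemize}
\item[(A)] The cohomology of a $(\varphi,\Gamma)$-module over $\Rob_A$ is computed by a complex of finite projective $A$-modules in degrees $0,1,2$, compatibly with base change to affinoid $A$-algebras (\cite{KPX}, \S 4.4).
\item[(B)] A $(\varphi,\Gamma)$-module of rank one over $\Rob_A$ is, up to a line bundle on $A$, of the form $\Rob_A(\delta)$ for a unique continuous character $\delta: \Q_p^\times \rightarrow A^\times$. The same holds for $F$ in place of $\Q_p$ (\cite{KPX}, Theorem~6.2.14).
\item[(C)] For $\delta:\Q_p^\times \rightarrow E^\times$, the group $H^0(\Rob_E(\delta))$ is zero unless $\delta = x^{-i}$ with $i \ge 0$. The group $H^2(\Rob_E(\delta))$ is zero unless $\delta = x^{i}\,\unr(p^{-1})$ with $i \ge 1$. The Euler characteristic is $-1$ (\cite{KPX}, Proposition~6.2.8).
\end{itemize}

A character $\delta: F^\times \rightarrow A^\times$ has a weight $\wt_\sigma(\delta) \in A$ for each $\sigma: F \rightarrow E$. We normalize these so that $\prod \sigma^{n_\sigma}$ has weights $n_\sigma$. They are the Sen weights of the associated module.

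Let $\rho: \Gal_{\Q_p} \rightarrow \GG(A)$ be continuous. Then $V \mapsto \Drig(V \circ \rho)$ is an exact tensor functor on representations of $\GG$. It defines a $\GG$-torsor $\PP$ over $\Spec\, \Rob_A$ with an action of $\varphi$ and $\Gamma$.

\begin{df} \label{df:tri}
A \emph{triangulation} of $\rho$ is a section of the flag bundle $\PP/\BB$ over $\Spec\,\Rob_A$ which is invariant under $\varphi$ and $\Gamma$.
\end{df}

A triangulation attaches a $(\varphi,\Gamma)$-module $D(U)$ to each representation $U$ of $\BB$, compatibly with exact sequences and tensor products. After restriction to $F$ the structure group is $B$. So each character $\lambda$ of $T$ gives a module $L_\lambda$ of rank one over $F$, and by (B) a character $\delta_\lambda$ of $F^\times$. Define $\kappa_\sigma \in \ttt \otimes A$ by
$$\langle \lambda, \kappa_\sigma \rangle = \wt_\sigma(\delta_\lambda).$$
The \emph{weight} $\kappa$ of the triangulation is $\kappa_\sigma$ for $\sigma$ the inclusion $F \subset E$. If $F \ne \Q_p$, the restriction of $D(\mathrm{Ind}_B^{\BB}\lambda)$ to $F$ is $L_\lambda \oplus L_{\theta\lambda}$, and $\Gal(F/\Q_p)$ exchanges the summands. Hence $\kappa_\sigma = \theta\kappa$ for the other embedding.

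\subsection{The Triangulation of $\rho_0$} \label{section:example}

The eigenvalues of $\varphi$ on $D_{\mathrm{cris}}(\rho_f)$ are $a^{-1}$ and $b^{-1}$ (see~\cite{Saito}). Since $v(b)>0$, weak admissibility shows that the eigenline for $b^{-1}$ is not $\mathrm{Fil}^0$. The saturated submodule of $\Drig(\rho_f)$ attached to this line (\cite{BC}, \S 2.4) therefore has weight $w$, and we obtain
$$0 \rightarrow \Rob_E(x^w\,\unr(b^{-1})) \rightarrow \Drig(\rho_f) \rightarrow \Rob_E(\unr(a^{-1})) \rightarrow 0.$$
The ratio of the two characters is $\delta = x^w\,\unr(u)$. Now $\iota$ maps the upper triangular subgroup into $B$, and $\theta \in \BB$. So this sequence defines a triangulation $\beta_0$ of $\rho_0$. Its parameters are $(\delta \circ N_{F/\Q_p})^{\langle\lambda,\nu\rangle}$, and its weight is $w\nu$. Write $D_0(U)$ for the associated modules. Each $D_0(U)$ is a successive extension of modules $\Rob_E(\delta^h)$ and $\Rob_E(\delta^h\psi)$, where $h$ runs over the weights of $\nu$ on $U$.

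\begin{lemma} \label{lemma:coh}
If zero is not a weight of $\nu$ on $U$, then $H^0(D_0(U))=H^2(D_0(U))=0$ and $\dim H^1(D_0(U)) = \dim U$. This applies in particular to $U = \g/\bb$.
\end{lemma}

\begin{proof}
The characters $\delta^h$ and $\delta^h\psi$ have weight $hw$ and take the value $\pm u^h p^{hw}$ at $p$. For $h \ne 0$ they are not among the exceptions in (C), by~(\ref{eq:u}).
\end{proof}

\subsection{Criteria to be de Rham or Crystalline}

The next lemma is the analogue of~\cite{BC}, Proposition~2.3.4.

\begin{lemma} \label{lemma:dR}
Let $A$ be $E$ or $E[\epsilon]$. Suppose that $\rho: \Gal_{\Q_p} \rightarrow \GG(A)$ has a triangulation whose weight is a strictly dominant cocharacter. Then $\g \otimes A$, with the action of $\rho$, is de Rham.
\end{lemma}

\begin{proof}
We may restrict to $\Gal_F$. There is an exact functor from $(\varphi,\Gamma)$-modules to semilinear representations of $\Gal_F$ on free $\BdR$-modules, which sends $\Drig(V)$ to $\BdR \otimes_{\Q_p} V$ (see~\cite{Berger2}). Its values decompose according to the embeddings $\sigma: F \rightarrow E$, and we treat one $\sigma$ at a time. Let $t$ be the usual uniformizer of $\BdR$.

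The cocharacter $\kappa_\sigma$ is strictly dominant. So the sum $\g_{\ge n}$ of its weight spaces of weight at least $n$ is stable under $B$, and $B$ acts on $\g_{\ge n}/\g_{\ge n+1}$ through $T$. The Sen operator on the $\sigma$-part of the corresponding graded piece is the scalar $n$. By Tate's theorem, $H^1(F,t^m\BdR)=0$ for $m>0$. It follows first that this graded piece is a sum of copies of $t^n\BdR$. It follows next that the filtration splits, because the larger values of $n$ occur in the submodules. After inverting $t$ the representation is therefore trivial.
\end{proof}

\begin{lemma} \label{lemma:crys}
In the situation of Lemma~\ref{lemma:dR} with $A=E$, suppose that for every root $\alpha$:
\begin{enumerate}
\item $\delta_\alpha(y) = \prod_\sigma \sigma(y)^{\langle\alpha,\kappa_\sigma\rangle}$ for all $y \in \Ot_F^\times$.
\item $v(\delta_\alpha(p)) - \sum_\sigma \langle\alpha,\kappa_\sigma\rangle \ne -[F:\Q_p]$.
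\end{enumerate}
Then $\rho|_{\Gal_F}$ is crystalline.
\end{lemma}

\begin{proof}
Over $F$, the module $D(\g)$ is a successive extension of trivial modules and of the $L_\alpha$. By the first hypothesis these are all crystalline. Since $D(\g)$ is de Rham, it is potentially semistable~\cite{Berger1}. Inertia acts on its $D_{\mathrm{pst}}$ unipotently and through a finite quotient, hence trivially. So $D(\g)$ is semistable.

Its $D_{\mathrm{st}}$ is a semisimple Lie algebra, on which $\varphi$ is an automorphism and the monodromy operator $N$ is a derivation. Thus $N = \ad(n)$ for a unique $n$, and the relation $N\varphi = p\varphi N$ gives $\varphi(n) = p^{-1}n$. The slopes of $\varphi$ are $0$ and the numbers
$$\frac{1}{[F:\Q_p]}\Bigl(v(\delta_\alpha(p)) - \sum_\sigma \langle\alpha,\kappa_\sigma\rangle\Bigr).$$
By the second hypothesis none of them is $-1$. Hence $n=0$.
\end{proof}

\subsection{Triangulations in Families} \label{section:families}

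\begin{lemma} \label{lemma:obs}
Let $A' \rightarrow A$ be a small extension of artinian local $E$-algebras with kernel $I$. Let $(\rho,\beta) \in \D(A)$, and let $\rho'$ lift $\rho$ to $A'$. There is a class
$$o(\rho') \in H^1(D_0(\g/\bb)) \otimes I$$
which vanishes if and only if $\beta$ lifts to a triangulation of $\rho'$. The lift is then unique. Altering $\rho'$ by a cocycle with values in $\g \otimes I$ alters $o(\rho')$ by the image of that cocycle.
\end{lemma}

\begin{proof}
Let $\PP'$ be the torsor attached to $\rho'$. The bundle $\PP'/\BB$ is smooth over the affine scheme $\Spec\,\Rob_{A'}$, and its relative tangent bundle along $\beta_0$ is $D_0(\g/\bb)$. So the sections lifting $\beta$ form a non-empty principal homogeneous space under $D_0(\g/\bb) \otimes I$, with compatible continuous actions of $\varphi$ and $\Gamma$. Let $o(\rho')$ be its class. This vanishes exactly when there is an invariant section. Such a section is unique, since $H^0(D_0(\g/\bb))=0$ by Lemma~\ref{lemma:coh}. Altering $\rho'$ by a cocycle twists the action of $\varphi$ and $\Gamma$ on $\PP'$ by a corresponding cocycle in $D_0(\g) \otimes I$. This acts on the lifted sections by translation, through $D_0(\g) \rightarrow D_0(\g/\bb)$.
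\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rep}]
Choose a lattice in $\g$ stable under $\rho_0$, and consider the generic fibre of the universal framed deformation ring of its reduction, as a representation of $\Gal_{\Q,S}$. Let $X$ be the closed subspace on which the universal representation takes values in $\GG$ and induces the natural map to $\Gal(K/\Q)$. Then $\rho_0$ defines a point of $X$, and the completed local ring at this point pro-represents the lifts of $\rho_0$ to $\GG$ (see~\cite{Kisin}, \S 9).

Let $V$ be the irreducible representation of $G$ whose highest weight is the sum of the positive roots, and let $V^+$ be its highest weight line. Extend $V$ to $\GG$ so that $\theta$ fixes $V^+$ pointwise. The orbit of $V^+$ gives a closed immersion $\GG/\BB \rightarrow \mathbf{P}(V)$. Write $D_0(V^+) = \Rob_E(\eta_0)$. Let $Y$ be an affinoid neighbourhood of $z_0 = (\rho_0,\eta_0)$ in the product of $X$ with the space of characters of $\Q_p^\times$. Over $Y$ we have a universal pair $(\rho,\eta)$, and we put
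$$\mathcal M = \Drig(V \circ \rho) \otimes \Rob(\eta^{-1}).$$
The weights of $\nu$ on $(V/V^+) \otimes (V^+)^{-1}$ are negative. By Lemma~\ref{lemma:coh}, $H^0(\mathcal M_{z_0})$ is therefore one dimensional, spanned by a generator $s_0$ of the line given by $\beta_0$. We now cut out $Z$ in three steps.

\medskip

\emph{Step 1: lifting $s_0$.} By (A), after shrinking $Y$ the cohomology of $\mathcal M$ is computed by a complex of free modules
$$\Ot(Y) \rightarrow \Ot(Y)^{d_1} \rightarrow \Ot(Y)^{d_2}$$
whose differentials vanish at $z_0$. Let $Y_1 \subset Y$ be the closed subspace on which the first differential is zero. Over $Y_1$ there is an invariant element $s \in \mathcal M$ lifting $s_0$. An artinian point $\Spec\,A \rightarrow Y$ centred at $z_0$ factors through $Y_1$ if and only if $s_0$ lifts to $H^0(\mathcal M_A)$. In that case $H^0(\mathcal M_A)$ is free of rank one, generated by $s$.

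\medskip

\emph{Step 2: after shrinking $Y_1$, the element $s$ generates a direct summand.} The module $\mathcal M$, its Frobenius and the element $s$ are defined over the product of $Y_1$ with some annulus $\{0 < v(\pi) \le \varepsilon\}$, where $\pi$ is the variable of the Robba ring. Take $\varepsilon$ small enough that $s_0$ has no zero on this annulus and that $\varphi$ multiplies $v(\pi)$ by $p$ there. Let $s_1,\dots,s_k$ be the values on $s$ of a set of generators of the dual of $\mathcal M$. Let $C$ be the closed annulus $\{\varepsilon/p \le v(\pi) \le \varepsilon\}$. There are functions $g_j$ on $C$ such that $\sum g_j s_j - 1$ vanishes on $\{z_0\} \times C$. After shrinking $Y_1$, this function has norm less than one on $Y_1 \times C$, so $s$ has no zero there.

Since $\varphi(s)=s$ and the linearization of $\varphi$ is an isomorphism, $s$ has no zero on $Y_1 \times \varphi^{-n}(C)$ for any $n \ge 0$. These sets cover the product of $Y_1$ with the whole annulus. That product is quasi-Stein, so the $s_j$ generate the unit ideal, as required.

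\medskip

\emph{Step 3: the flag condition.} The line generated by $s$ is an invariant section of $\mathbf{P}(\Drig(V \circ \rho))$ over $\Spec\,\Rob_{\Ot(Y_1)}$. Pull back along it the ideal of the closed subscheme $\PP/\BB$. The Laurent coefficients of the elements of the resulting ideal generate an ideal of $\Ot(Y_1)$. Let $Z \subset Y_1$ be its zero locus. It contains $z_0$, and over $Z$ the section is a triangulation.

\medskip

An artinian point of $Z$ centred at $z_0$ thus gives an element of $\D(A)$. Conversely, let $(\rho,\beta) \in \D(A)$. By (B) we have $D(V^+) \simeq \Rob_A(\eta)$ for a unique $\eta$ lifting $\eta_0$, and this isomorphism provides a lift of $s_0$ to $H^0(\mathcal M_A)$. By Step~1, the point $(\rho,\eta)$ lies in $Y_1$ and the line generated by $s$ is $D(V^+)$. This line lies in $\PP/\BB$, so the point lies in $Z$ and its triangulation is $\beta$. The two constructions are inverse to each other.
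\end{proof}

\end{document}
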